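\documentclass[11pt, reqno]{amsart}

\usepackage[top=3.5cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\emphsf}[1]{{\sf #1}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Knum}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
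\newcommand{\cT}{\mathscr{T}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hcC}{\widehat{\cC}}
\newcommand{\hcM}{\widehat{\cM}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rO}{\mathsf{O}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{\mathrm{R}\Gamma_{\mathfrak m}}
\newcommand{\mass}{\mathsf{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Fact}{Fact}
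\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title[Stability conditions and hypersurfaces in Grassmannians]{Inducing stability conditions on Kuznetsov components of hypersurfaces in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth hypersurface of degree $d$ in $\Gr(k,n)$, where $k$ and $n$ are coprime and $3 \le d \le n$. We prove that Kuznetsov's fractional Calabi--Yau component of $\Db(X)$ carries a Bridgeland stability condition of Gepner type. As consequences, we obtain Serre invariant stability conditions, noetherian bounded t-structures, and proper moduli spaces for these categories, as well as Gepner points for Calabi--Yau hypersurfaces in these Grassmannians. The proof rests on a criterion for inducing t-structures and stability conditions along a triangular system of functors, and on a linearity estimate for a noncommutative resolution of the cone over the Grassmannian.
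\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the geometry of a Fano variety $X$ is governed by its Kuznetsov component, the part of $\Db(X)$ that remains after a natural exceptional collection is removed. Kuznetsov~\cite{Kuz} showed that this component is fractional Calabi--Yau whenever $X$ is a hypersurface in a variety with a rectangular Lefschetz decomposition. Two basic infinite series of such ambient varieties are:
\begin{itemize}
\item the projective spaces; and
\item the Grassmannians $\Gr(k,n)$ with $k$ and $n$ coprime.
\end{itemize}

To do geometry with these categories, for instance to form moduli spaces of their objects, one needs a t-structure, and preferably a stability condition in the sense of Bridgeland~\cite{Bri}. Chunyi Li~\cite{Li} proved that $\Db(X)$ always has a stability condition. Nothing of this kind is automatic for a semiorthogonal component: phantoms have no stability conditions, and Kuznetsov, Liu, and Perry~\cite[Question~1.1]{KLP} asked whether bounded t-structures exist. We study both problems for Kuznetsov's categories.

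\begin{question}
\label{question}
Do the fractional Calabi--Yau categories of~\cite{Kuz} admit bounded t-structures? Do they admit stability conditions?
\end{question}

Positive answers were first found in low dimensions, for example for cubic and Gushel--Mukai varieties~\cite{BLMS, PPZ}. The method of~\cite{KLP} gives bounded t-structures in any dimension, provided there are no forward morphisms in the exceptional collection; this covers hypersurfaces of index $1$ in projective space. Wu~\cite{Wu} constructed stability conditions for hypersurfaces of degree $3$, $4$, and $6$, and Aravena, Liu, and Tevelev~\cite{ALT} constructed the Gepner type stability conditions predicted by Toda~\cite{Tod}, thereby settling the first series.

Here we settle the second series in every degree $d \ge 3$. The exceptional collections involved have many forward morphisms, and their length and the ranks of their members are unbounded.

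\subsection{Hypersurfaces in Grassmannians}
\label{ss:intro-main}

Let $M = \Gr(k,n)$, where $2 \le k \le n-2$ and $\gcd(k,n) = 1$, and let $\cU$ be the tautological subbundle. Consider the set of Young diagrams
\begin{equation*}
\bY = \{\, \kappa = (\kappa_1 \ge \dots \ge \kappa_k \ge 0) \mid \kappa_i \le (n-k)(k-i)/k \text{ for all } i \,\},
\end{equation*}
and let $E = \bigoplus_{\kappa \in \bY} \Sigma^\kappa \cU$ be the sum of the corresponding Schur functors of $\cU$. By a theorem of Fonarev~\cite{Fon}, the summands of $E$ form an exceptional collection, and the category $\cB$ they generate gives a semiorthogonal decomposition
\begin{equation}
\label{eq:fonarev}
\Db(M) = \langle \cB, \cB(1), \dots, \cB(n-1) \rangle.
\end{equation}
Let $X \subset M$ be a smooth hypersurface of degree $d \le n$. Its \emphsf{Kuznetsov component} $\cA_X$ is defined by
\begin{equation}
\label{eq:kuznetsov}
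\Db(X) = \langle \cA_X, \cB_X, \cB_X(1), \dots, \cB_X(n-d-1) \rangle,
\end{equation}
where $\cB_X$ is the restriction of $\cB$; thus $\cA_X = \Db(X)$ if $d = n$. (The papers~\cite{Fon, Kuz} use $\cU^\vee$ in place of $\cU$. This replaces $\cA_X$ by its opposite category, which does not affect our results.) By~\cite{Kuz}, the \emphsf{rotation functor}
\begin{equation}
\label{eq:rotation}
\rO(F) = \cone\big( \RHom(E|_X, F(1)) \otimes^{\mathrm L}_{\mathrm{End}(E)} E|_X \to F(1) \big)
\end{equation}
is an autoequivalence of $\cA_X$ with $\rO^d \simeq [2]$, and the Serre functor of $\cA_X$ is
\begin{equation}
\label{eq:serre}
\rS_{\cA_X} \simeq \rO^{d-n}[\dim X].
\end{equation}

Following~\cite{Tod}, given an autoequivalence $\Phi$ and $\lambda \in \bR$, we say that a stability condition $(Z,\cP)$ is of \emphsf{Gepner type} $(\Phi,\lambda)$ if $Z \circ \Phi = e^{i\pi\lambda} Z$ and $\Phi(\cP(\phi)) = \cP(\phi+\lambda)$ for all $\phi$.

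\begin{theorem}
\label{thm:main}
Let $X \subset \Gr(k,n)$ be a smooth hypersurface of degree $d$, where $\gcd(k,n) = 1$ and $3 \le d \le n$. Then $\cA_X$ admits a numerical stability condition of Gepner type $(\rO, 2/d)$. It satisfies the support property on the full numerical Grothendieck group, as well as a mass--Hom bound.
\end{theorem}

The mass--Hom bound is recalled in~\S\ref{ss:mass}.

\subsection{Triangular systems}
\label{ss:intro-systems}

The category $\cA_X$ consists of graded matrix factorizations over the algebra $\Lambda = \bigoplus_j \Hom(E,E(j))$, a noncommutative resolution of the cone over $M$ (cf.~\cite{SvdB}). This algebra is finite over a polynomial ring, so $\cA_X$ has a forgetful functor to a category $\cM$ of ordinary matrix factorizations, where a stability condition is provided by~\cite{ALT}. Polishchuk's theorem~\cite[Theorem~2.1.2]{Pol}, which is also the tool used in~\cite{Li}, would pull it back if tensoring with $\Lambda$ did not decrease phases. The obstacle is that $\Lambda$ has module generators of positive degree.

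We therefore split the forgetful functor into pieces, one for each summand of $E$, and treat them like the restrictions to the strata of a stratified space. Each piece gets a ``stalk'' and a ``costalk'', which differ from it only by contributions of the earlier pieces. We call an admissible subcategory of the derived category of a smooth projective variety simply a \emphsf{component}, and we write $u^*$ for the left adjoint of a functor $u$.

\begin{definition}
\label{def:system}
Let $\cC$ and $\cM$ be components. A \emphsf{triangular system} consists of functors $c_a, e_a, s_a \colon \cC \to \cM$ and morphisms $c_a \to e_a \to s_a$, for $1 \le a \le r$, such that:
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item \label{it:triangularity}
(\emphsf{Triangularity}) The cones of $c_a \to e_a$ and $e_a \to s_a$ lie in the triangulated category generated by the functors $T \circ e_b$, where $b < a$ and $T$ is an endofunctor of $\cM$.
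\item \label{it:generation}
(\emphsf{Generation}) The images of $e_1^*, \dots, e_r^*$ thickly generate $\cC$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:inducing}
Let $(c_a \to e_a \to s_a)_{1 \le a \le r}$ be a triangular system of functors $\cC \to \cM$.
\begin{enumerate}[label={\textup{(\alph*)}}]
\item \label{it:inducing-t}
Let $(\cM^{\le 0}, \cM^{\ge 0})$ be a bounded t-structure for which all the functors $s_b \circ c_a^*$ are right t-exact. Then there is a bounded t-structure on $\cC$ with
\begin{equation*}
\cC^{\le 0} = \{ F \mid s_aF \in \cM^{\le 0} \textup{ for all } a \}, \qquad
\cC^{\ge 0} = \{ F \mid c_aF \in \cM^{\ge 0} \textup{ for all } a \}.
\end{equation*}
\item \label{it:inducing-stab}
Let $\sigma = (Z,\cP)$ be a stability condition on $\cM$ with a mass--Hom bound, such that all the functors $s_b \circ c_a^*$ preserve $\cP(>\phi)$ for every $\phi$. Then for all sufficiently small $t > 0$ there is a stability condition $\sigma_t$ on $\cC$ with a mass--Hom bound and with central charge
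\begin{equation*}
Z_t = \sum\nolimits_a t^a \, Z \circ e_a.
\end{equation*}
If $\sigma$ is of Gepner type $(\Psi,\lambda)$, and $\Phi$ is an autoequivalence of $\cC$ with $e_a \Phi \simeq \Psi e_a$ and $s_a \Phi \simeq \Psi s_a$ for all $a$, then $\sigma_t$ is of Gepner type $(\Phi,\lambda)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $r = 1$ this is a form of Polishchuk's theorem. The formulas in~\ref{it:inducing-t} are modeled on the gluing of t-structures in~\cite{BBD} and~\cite{Bez}. The idea in~\ref{it:inducing-stab} of giving the later strata very small mass is in the spirit of~\cite{BPPW}.
\end{remark}

For Grassmannians, the hypothesis on $s_b \circ c_a^*$ becomes a bound on the degrees of certain syzygies over $\Lambda$. For the first stratum it follows from the Koszul property of the Pl\"ucker ring. For the others we deduce it from the staircase complexes of~\cite{DS, Fon}. The resulting bound does not depend on $k$ or $n$ (Proposition~\ref{prop:layers}), and this is what makes it usable in the range $d \le n$.

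\subsection{Applications}

Let $X$ be as in Theorem~\ref{thm:main}.

\subsubsection*{Serre invariance and Gepner points}
By~\eqref{eq:serre}, the Serre functor of $\cA_X$ preserves our stability condition up to a rotation by the Calabi--Yau dimension $k(n-k)+1-2n/d$. When $d = n$, the variety $X$ is Calabi--Yau and we obtain a Gepner point in the stability manifold of $\Db(X)$. In physics, the corresponding phase is the nonabelian gauge theory studied by Hori and Tong~\cite{HT}, rather than a Landau--Ginzburg orbifold.

\subsubsection*{t-structures and moduli spaces}
The theorem also gives the following.

\begin{corollary}
\label{cor:applications}
In the situation of Theorem~\textup{\ref{thm:main}}:
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item \label{it:noetherian}
$\cA_X$ admits a noetherian bounded t-structure.
\item \label{it:residual}
The residual category $\cR_X = {}^\perp\langle \cO_X, \dots, \cO_X(n-d-1) \rangle$ considered in~\textup{\cite{KLP}} admits a bounded t-structure.
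\item \label{it:moduli}
The semistable objects of $\cA_X$ of a fixed numerical class and phase form an algebraic stack of finite type, which has a proper good moduli space.
\end{enumerate}
\end{corollary}

\subsection{Further directions}

Our answer to Question~\ref{question} for Grassmannians is not complete, since the argument does not cover $d = 1, 2$. In those degrees the syzygies of the Pl\"ucker ring grow too quickly for the first stratum. It would also be natural to look for analogues of the staircase estimate on other homogeneous varieties.

\subsection{Organization of the paper}

We collect background material in~\S\ref{sec:prelim}. The two parts of Theorem~\ref{thm:inducing} are proved in~\S\ref{sec:t} and~\S\ref{sec:stab}. The algebra $\Lambda$ and its syzygies are the subject of~\S\ref{sec:lambda}, which is independent of those two sections. In~\S\ref{sec:applications} we build the triangular system on $\cA_X$ and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:applications}.

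\subsection{Conventions}

We work over $\bC$. Categories, functors, and morphisms of functors are DG enhanced. We write $\hom^\bullet(G,F) = \sum_i \dim \Hom(G,F[i])$. Stability conditions are numerical and satisfy the support property on $\Knum$. Modules are right modules unless we say otherwise, and $N(j)_l = N_{j+l}$. Complexes of modules are indexed homologically.

\section{Preliminaries}
\label{sec:prelim}

This section records what we need about components, masses, and matrix factorizations.

\subsection{Components}
\label{ss:components}

A component $\cC$ is smooth, proper, and idempotent complete. It has a classical generator $G$ and a Serre functor, and $\Knum(\cC)$ is a lattice of finite rank. Every functor between components has both adjoints, and every endofunctor of $\cC$ lies in the thick subcategory generated by $\RHom(G,-) \otimes G$. For each $G' \in \cC$ we have $\hom^\bullet(G',-) \le \mathrm{const} \cdot \hom^\bullet(G,-)$. Hence any norm on $\Knum(\cC) \otimes \bR$ satisfies
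\begin{equation}
\label{eq:norm}
\| F \| \le \mathrm{const} \cdot \hom^\bullet(G,F).
\end{equation}

We write $\hcC$ for the Ind-completion of $\cC$. Functors and adjunctions extend to Ind-completions, and the extended functors preserve coproducts. An object $F \in \hcC$ lies in $\cC$ if and only if $\hom^\bullet(G,F) < \infty$, see~\cite{TV}. Any set of objects of $\cC$ generates a t-structure on $\hcC$, whose connective part is the closure of the set under $[1]$, extensions, and coproducts~\cite[Theorem~A.1]{AJS}. If the set is the connective part of a t-structure on $\cC$, then the inclusion $\cC \to \hcC$ is t-exact.

\subsection{Masses}
\label{ss:mass}

Let $\sigma = (Z,\cP)$ be a stability condition on a component $\cM$. For $N \in \cM$, let $\mass_\psi(N)$ be the value of $|Z|$ on the Harder--Narasimhan factor of $N$ of phase $\psi$. The \emphsf{mass} of $N$ is $\mass(N) = \sum_\psi \mass_\psi(N)$. For $\theta \in \bR$ we put
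\begin{equation*}
\rho^+_\theta(N) = \sum_{\psi > \theta} \mass_\psi(N) \, |\sin \pi(\psi - \theta)|, \qquad
\rho^-_\theta(N) = \sum_{\psi \le \theta} \mass_\psi(N) \, |\sin \pi(\psi - \theta)|.
\end{equation*}
We say that $\sigma$ has a \emphsf{mass--Hom bound} if $\hom^\bullet(G,-) \le \mathrm{const} \cdot \mass(-)$ for a classical generator $G$ (cf.~\cite{HLR}). By~\eqref{eq:norm}, such a bound implies the support property.

\begin{lemma}
\label{lem:mass}
The functions $\rho^+_\theta$, $\rho^-_\theta$, and $\mass$ are subadditive on distinguished triangles. If $\sigma$ has a mass--Hom bound, then every endofunctor $T$ of $\cM$ satisfies $\mass(TN) \le \mathrm{const} \cdot \mass(N)$.
\end{lemma}

\begin{proof}
The function $\mathrm{Im}(e^{-i\pi\theta}Z)$ is additive and nonnegative on the heart $\cP(\theta,\theta+1]$. Summing it over the cohomology objects of $N$ in degrees $\le 0$ gives $\rho_\theta^+(N)$, and summing over degrees $> 0$ gives $\rho^-_\theta(N)$. So both are subadditive by the long exact sequence. The same then holds for $\mass = \frac{\pi}{2} \int_0^1 (\rho^+_\theta + \rho^-_\theta) \, d\theta$, a fact due to Ikeda~\cite{Ike}. It follows that the functors satisfying the last assertion form a thick subcategory, and this subcategory contains $\RHom(G,-) \otimes G$.
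\end{proof}

\subsection{Matrix factorizations}
\label{ss:mf}

Let $\Gamma$ be a nonnegatively graded algebra of finite graded global dimension which is finite over a central polynomial subalgebra. Let $w \in \Gamma_d$ be a central nonzerodivisor. A \emphsf{factorization} of $w$ is a diagram $N_1 \to N_0 \to N_1(d)$ of graded modules in which both compositions are $w$. Let $\Fact(\Gamma,w)$ be the Verdier quotient of the homotopy category of factorizations by the totalizations of short exact sequences. In this category $[2] = (d)$. Let $\MF(\Gamma,w)$ be the full subcategory of objects isomorphic to factorizations with finitely generated terms.

We use the following standard facts, see~\cite[\S3]{Orl}, \cite[\S3]{Pos}, and~\cite{BDFIK}. Every factorization is isomorphic to one with projective terms, which can be taken finitely generated for objects of $\MF(\Gamma,w)$. Morphisms out of a factorization with projective terms are computed in the homotopy category. Finally, sending a $\Gamma/w$-module $L$ to $(0 \to L \to 0)$ induces an equivalence
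\begin{equation}
\label{eq:sg}
\Db(\gr \Gamma/w)/\mathrm{Perf} \simeq \MF(\Gamma,w).
\end{equation}
Tensor products and inner Homs of factorizations with bounded complexes are always totalized.

From~\cite{ALT} we need only the Fermat case.

\begin{theorem}[{\cite{ALT}}]
\label{thm:ALT}
Let $S = \bC[x_1,\dots,x_\nu]$ be standard graded and let $W = x_1^d + \dots + x_\nu^d$, where $\nu > d \ge 3$. Then $\MF(S,W)$ has a stability condition of Gepner type $((1), 2/d)$.
\end{theorem}

Here $\MF(S,W)$ is a component, namely the Kuznetsov component of the Fermat hypersurface~\cite{Orl}. It is thickly generated by the objects $\bC(j)$, because the singularity is isolated. Differentiating the matrices of a free factorization shows that $\partial W/\partial x_i$ acts null-homotopically on it. So for $\beta = \nu d$,
\begin{equation}
\label{eq:nilpotent}
\text{the $\beta$-th power of any linear form acts by zero on every object of $\Fact(S,W)$.}
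\end{equation}

\begin{lemma}
\label{lem:fermat-mass}
The stability condition of Theorem~\textup{\ref{thm:ALT}} has a mass--Hom bound.
\end{lemma}

\begin{proof}
Represent $N$ by a minimal free factorization, of total rank $\ell$. Then $N \otimes_S \bC$ has zero differentials, so it is a direct sum of $\ell$ shifts and twists of $\bC$. By the Koszul resolution it is also an iterated extension of $2^\nu$ shifts and twists of $N$. Twists preserve mass, so $\ell \cdot \mass(\bC) \le 2^\nu \mass(N)$. Since $\hom^\bullet(N,\bC(j)) \le \ell$, the claim follows from Serre duality.
\end{proof}

\section{Induced t-structures}
\label{sec:t}

In this section we prove Theorem~\ref{thm:inducing}\ref{it:inducing-t}. As in~\cite{Pol} and~\cite[Appendix~A]{KLP}, we generate a t-structure on $\hcC$ and then show that its truncation functors preserve $\cC$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:inducing}\ref{it:inducing-t}}]
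If $G$ is a classical generator of $\cM$, then $\bigoplus_a e_a^*G$ is one of $\cC$. Hence an object $F \in \hcC$ lies in $\cC$ if all $e_aF$ lie in $\cM$, and it vanishes if all $e_aF$ vanish.

Give $\hcM$ the t-structure generated by $\cM^{\le 0}$, and give $\hcC$ the t-structure generated by the subcategories $c_a^*(\cM^{\le 0})$. By adjunction and by the right t-exactness of $s_b \circ c_a^*$, we have
\begin{equation}
\label{eq:big}
\hcC^{\ge 1} = \{ F \mid c_aF \in \hcM^{\ge 1} \text{ for all } a \}
\qquad \text{and} \qquad
s_b(\hcC^{\le 0}) \subset \hcM^{\le 0} \text{ for all } b.
\end{equation}
Let $F \in \cC$, and let $F' \to F \to F''$ be its truncation triangle, with $F' \in \hcC^{\le 0}$ and $F'' \in \hcC^{\ge 1}$.

We claim that $e_aF'$ and $e_aF''$ lie in $\cM$, and argue by induction on $a$. By triangularity and the induction hypothesis, the objects
\begin{equation*}
N' = \cone(e_aF' \to s_aF')[-1] \qquad \text{and} \qquad N'' = \cone(c_aF'' \to e_aF'')
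\end{equation*}
lie in $\cM$. The object $e_aF \in \cM$ has a filtration whose successive factors are $N'$, $s_aF'$, $c_aF''$, and $N''$. Therefore the middle part $Y$ of this filtration lies in $\cM$. It sits in a triangle
\begin{equation*}
s_aF' \to Y \to c_aF'',
\end{equation*}
which by~\eqref{eq:big} is the truncation triangle of $Y$. So $s_aF'$ and $c_aF''$ lie in $\cM$, and the claim follows.

Thus $F', F'' \in \cC$, and the t-structure on $\hcC$ restricts to $\cC$. By~\eqref{eq:big}, its coconnective part is as stated and its connective part is contained in the stated one. Conversely, suppose that $s_aF \in \cM^{\le 0}$ for all $a$. Then also $s_aF'' \in \cM^{\le 0}$, whereas $c_aF'' \in \cM^{\ge 1}$. If $e_bF'' = 0$ for all $b < a$, triangularity gives $c_aF'' \cong e_aF'' \cong s_aF''$, and so $e_aF'' = 0$. By induction $F'' = 0$, so $F$ is connective. Boundedness is clear from the two formulas.
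\end{proof}

\section{Induced stability conditions}
\label{sec:stab}

Applying the previous section at every phase gives a family of t-structures on $\cC$ indexed by $\bR$. In~\S\ref{ss:correcting} we show that such a family can be corrected to a stability condition once it is approximately compatible with a central charge. In~\S\ref{ss:stab-proof} we verify this compatibility for $Z_t$.

\subsection{Correcting a family of t-structures}
\label{ss:correcting}

\begin{setup}
\label{setup:family}
Let $\cC$ be a component with classical generator $G$. For each $\phi \in \bR$, let $\cQ(>\phi)$ be the connective part of a bounded t-structure on $\cC$, and let $\cQ(\le \phi)$ be its right $\Hom$-orthogonal. Assume that $\cQ(>\phi)$ decreases as $\phi$ increases, and that $\cQ(>\phi+1) = \cQ(>\phi)[1]$. We put $\cQ(\phi,\phi'] = \cQ(>\phi) \cap \cQ(\le \phi')$ and $\delta = 1/20$.
\end{setup}

The next result is a variant of the deformation argument in~\cite[\S7]{Bri}. We give the proof because we do not start from a stability condition.

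\begin{proposition}
\label{prop:correcting}
In Setup~\textup{\ref{setup:family}}, let $Z \colon \Knum(\cC) \to \bC$ be a homomorphism. Assume there is a constant $C$ such that, for $0 < \phi' - \phi \le 3/4$, every nonzero $F \in \cQ(\phi,\phi']$ satisfies
\begin{equation}
\label{eq:approx}
Z(F) \in \bR_{>0} \cdot e^{i\pi(\phi - \delta,\, \phi' + \delta)}
\qquad \text{and} \qquad
\hom^\bullet(G,F) \le C |Z(F)|.
\end{equation}
Then $Z$ is the central charge of a stability condition with a mass--Hom bound. It is of Gepner type $(\Phi,\lambda)$ whenever $Z \circ \Phi = e^{i\pi\lambda}Z$ and $\Phi(\cQ(>\phi)) = \cQ(>\phi+\lambda)$ for all $\phi$.
\end{proposition}

\begin{proof}
For $\theta \in \bR$ put $r_\theta = \mathrm{Im}(e^{-i\pi\theta}Z)$ and $\cE_\theta = \cQ(\theta-\delta,\theta+\delta]$. Given a distinguished triangle $F_1 \to F \to F_2$ with terms in $\cE_\theta$, we call $F_1$ a strict subobject and $F_2$ a strict quotient of $F$. Let $\cT_\theta \subset \cE_\theta$ consist of the objects whose nonzero strict quotients all have $r_\theta > 0$. Let $\cF_\theta \subset \cE_\theta$ consist of the objects whose strict subobjects all have $r_\theta \le 0$.

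\emph{Step 1: every $F \in \cE_\theta$ has a strict subobject in $\cT_\theta$ with quotient in $\cF_\theta$.}
The charges of objects of $\cE_\theta$ lie in an acute sector. So a strict subobject $F_1$ satisfies $|Z(F_1)| \le |Z(F)|$, with equality only if $F_1 = F$. By~\eqref{eq:approx} and~\eqref{eq:norm}, only finitely many classes $[F_1]$ occur. Choose $F_1$ with $r_\theta(F_1)$ maximal and, subject to this, with $|Z(F_1)|$ minimal. Strict subobjects of $F_1$, and preimages of strict subobjects of $F_2$, are strict subobjects of $F$. Hence $F_1 \in \cT_\theta$ and $F_2 \in \cF_\theta$.

\emph{Step 2: $\Hom(\cT_{\theta'},\cF_\theta) = 0$ for $\theta' \ge \theta$.}
Suppose $T \to F$ is a nonzero such morphism. Then $\theta' < \theta + 2\delta$, so both objects lie in the heart $\cQ(\theta - \frac12, \theta + \frac12]$. Let $I$ and $J$ be the image and the kernel in this heart. Then $I \in \cQ(\theta'-\delta,\theta+\delta]$ and $J \in \cQ(\le \theta'+\delta)$. Let $J_1 \to J \to J_2$ be the truncation triangle at $\theta'-\delta$. The object $T/J_1$ is a quotient of $T$ and an extension of $I$ by $J_2$, so it is a nonzero strict quotient of $T$ in $\cE_{\theta'}$. Thus $r_{\theta'}(T/J_1) > 0$. Since $r_{\theta'}(J_2) \le 0$ by~\eqref{eq:approx}, we get $r_{\theta'}(I) > 0$. Dually, truncating the cokernel at $\theta + \delta$ gives $r_\theta(I) \le 0$. By~\eqref{eq:approx} the phase of $Z(I)$ lies in $(\theta'-2\delta,\theta+2\delta)$, so it is both $> \theta'$ and $\le \theta$, a contradiction.

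\emph{Step 3: the corrected t-structures.}
Let $\cC_{>\theta}$ consist of the extensions of an object of $\cT_\theta$ by an object of $\cQ(>\theta+\delta)$. Let $\cC_{\le \theta}$ consist of the extensions of an object of $\cQ(\le \theta-\delta)$ by an object of $\cF_\theta$. By Step~2 we have $\Hom(\cC_{>\theta'},\cC_{\le \theta}) = 0$ for $\theta' \ge \theta$. By Step~1, every object is an extension of an object of $\cC_{\le \theta}$ by an object of $\cC_{>\theta}$. Since $\cC_{>\theta+1} = \cC_{>\theta}[1]$, the categories $\cC_{>\theta}$ are the connective parts of a decreasing family of bounded t-structures, with right $\Hom$-orthogonals $\cC_{\le\theta}$.

Let $0 < \theta' - \theta \le \frac12$ and let $F \in \cC_{>\theta} \cap \cC_{\le \theta'}$ be nonzero. Then $F \in \cQ(\theta-\delta,\theta'+\delta]$, and $F$ is an extension of an object of $\cT_\theta$ by an object of $\cQ(\theta+\delta,\theta'+\delta]$. Hence $r_\theta(F) > 0$. Similarly $r_{\theta'}(F) \le 0$. Therefore
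\begin{equation}
\label{eq:exact}
Z(F) \in \bR_{>0} \cdot e^{i\pi(\theta,\theta']}
\qquad \text{and} \qquad
1 \le \hom^\bullet(G,F) \le C|Z(F)|.
\end{equation}

\emph{Step 4: the slicing.}
Put $\cP'(\psi) = \cC_{\le \psi} \cap \bigcap_{\theta < \psi} \cC_{>\theta}$. By Step~3 these categories are compatible with shifts and with $Z$, and there are no morphisms from a higher to a lower phase. It remains to find Harder--Narasimhan filtrations, and it suffices to do so for $F$ as in~\eqref{eq:exact}. Any finite subdivision of $(\theta,\theta']$ gives a filtration of $F$. The charges of its nonzero factors lie in a quadrant and have length at least $1/C$, so their number is bounded. Choose a subdivision for which this number is maximal. Then each nonzero factor lies in $\cC_{>\vartheta}$ or in $\cC_{\le \vartheta}$ for every $\vartheta$. By~\eqref{eq:exact} it lies in $\cP'(\psi)$, where $\psi$ is the phase of its charge.

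The mass--Hom bound, and with it the support property, follows from~\eqref{eq:exact}. The last assertion holds because $\cP'$ is defined in terms of $\cQ$ and $Z$ alone.
\end{proof}

\subsection{The central charge}
\label{ss:stab-proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:inducing}\ref{it:inducing-stab}}]
By part~\ref{it:inducing-t}, we are in Setup~\ref{setup:family} with
\begin{equation*}
\cQ(>\phi) = \{ F \mid s_aF \in \cP(>\phi) \text{ for all } a \}, \qquad
\cQ(\le \phi) = \{ F \mid c_aF \in \cP(\le \phi) \text{ for all } a \}.
\end{equation*}
The charge $Z_t$ is numerical because the $e_a$ have adjoints. By Proposition~\ref{prop:correcting}, it is enough to verify~\eqref{eq:approx} for $Z_t$.

Fix $\eta > 0$ with $2\pi\eta < \sin(\pi\delta/2)$, and let $F \in \cQ(\phi,\phi+\eta]$. Put $N = e_aF$, and let $N^+$ and $N^-$ be the parts of $N$ of phases $> \phi + 2\eta$ and $\le \phi - \eta$. For $\theta \ge \phi + \eta$ we have $\rho^+_\theta(c_aF) = 0$, so Lemma~\ref{lem:mass} gives
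\begin{equation*}
\rho^+_\theta(N) \le \mass\big(\cone(c_aF \to e_aF)\big).
\end{equation*}
Add these inequalities for $\theta = \phi + \eta$ and $\theta = \phi + 2\eta$. Since $|\sin x| + |\sin(x - \pi\eta)| \ge \sin \pi\eta$ for all $x$, we obtain
\begin{equation*}
\sin(\pi\eta) \, \mass(N^+) \le 2 \, \mass\big(\cone(c_aF \to e_aF)\big).
\end{equation*}
In the same way, $\rho^-_\phi$ and $\rho^-_{\phi-\eta}$ bound $\mass(N^-)$ in terms of the cone of $e_aF \to s_aF$. By triangularity and Lemma~\ref{lem:mass}, there is thus a constant $C_1$, independent of $F$, $\phi$, and $a$, with
\begin{equation*}
\mass(N^+) + \mass(N^-) \le C_1 \sum\nolimits_{b < a} \mass(e_bF).
\end{equation*}
The remaining factors of $N$ have phases within $2\eta$ of $\phi$. Therefore
\begin{equation*}
|Z(e_aF) - e^{i\pi\phi} \mass(e_aF)| \le 2\pi\eta \, \mass(e_aF) + 2C_1 \sum\nolimits_{b<a} \mass(e_bF).
\end{equation*}
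Put $\mass_t(F) = \sum_a t^a \mass(e_aF)$, where $0 < t \le 1$. Multiplying by $t^a$ and summing, we find
\begin{equation*}
|Z_t(F) - e^{i\pi\phi} \mass_t(F)| \le (2\pi\eta + 2rC_1t) \, \mass_t(F).
\end{equation*}
For small $t$ the coefficient on the right is at most $\sin(\pi\delta/2)$. Then for $F \ne 0$ the phase of $Z_t(F)$ is within $\delta/2$ of $\phi$, and $|Z_t(F)| \ge \mass_t(F)/2 > 0$. Moreover, if $G = \bigoplus_a e_a^*G'$ for a classical generator $G'$ of $\cM$, the mass--Hom bound for $\sigma$ gives $\hom^\bullet(G,F) \le C_2 \, \mass_t(F)$, with $C_2$ independent of $F$.

Finally, an object of $\cQ(\phi,\phi']$ is an iterated extension of objects of $\cQ(\psi,\psi+\eta]$ with $\phi \le \psi < \phi'$. If $\phi' - \phi \le 3/4$, their charges lie in the sector of phases $[\phi - \delta/2, \phi' + \delta/2]$, whose angle is at most $4\pi/5$. This proves~\eqref{eq:approx}.
\end{proof}

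\section{The resolution of the cone over a Grassmannian}
\label{sec:lambda}

In~\S\ref{ss:orlov} we identify $\cA_X$ with a category of matrix factorizations over $\Lambda$. In~\S\ref{ss:staircase} we recall the staircase complexes, and in~\S\ref{ss:estimates} we use them to bound syzygies.

We keep the notation of~\S\ref{ss:intro-main}. Let $R = \bigoplus_j \rH^0(M,\cO(j))$ be the Pl\"ucker ring and let $f \in R_d$ be an equation of $X$. The graded algebra
\begin{equation*}
\Lambda = \bigoplus\nolimits_{j} \Hom(E(-j),E)
\end{equation*}
is finite and torsion free over $R$. Number the elements $\kappa^1 = \varnothing, \kappa^2, \dots, \kappa^r$ of $\bY$ so that $\kappa^b \subset \kappa^a$ implies $b \le a$. Let $\eps_a \in \Lambda_0$ be the idempotent of $\Sigma^{\kappa^a}\cU$, and let $L_a$ be the corresponding simple module in degree $0$. Note that $\eps_1 \Lambda \eps_1 = R$.

\subsection{Matrix factorizations and the Kuznetsov component}
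\label{ss:orlov}

The following is Orlov's theorem~\cite[Theorem~2.5]{Orl} for the algebra $\Lambda$. Since $\Lambda$ is not connected and we need to track the twist, we repeat the argument.

\begin{proposition}
\label{prop:orlov}
The algebra $\Lambda$ has finite graded global dimension. There is an equivalence $\MF(\Lambda,f) \simeq \cA_X$ which takes $(1)$ to $\rO$. This category is thickly generated by the objects $L_a(j)$.
\end{proposition}

\begin{proof}
For $j \ge 0$, the summands $\Sigma^\mu \cU^\vee$ of $E^\vee \otimes E(j)$ have $\mu_k \ge k-n$, so $\Ext^{>0}(E,E(j)) = 0$ by the Borel--Weil--Bott theorem. For $-n < j < 0$ we have $\RHom(E,E(j)) = 0$ by~\eqref{eq:fonarev}, and Serre duality determines the range $j \le -n$. Let $(B,Y,i)$ be either $(\Lambda,M,n)$ or $(\Lambda/f,X,n-d)$. It follows that $B$ is nonnegatively graded, and that its local cohomology at the vertex is the bimodule $B^*(i)[-\dim Y - 1]$, where $B^*$ is the graded dual. As $\RG N \cong N \otimes^{\mathrm L}_B \RG B$, for $N \in \Db(\gr B)$ we get
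\begin{equation}
\label{eq:local-duality}
\RHom(N,B(-j)) \cong \big((\RG N)_{j-i}\big)^\vee[-\dim Y - 1].
\end{equation}

The modules $\eps_aB(-j)$ form an infinite exceptional collection. Let $\Pi_{\ge 0}$ and $\Pi_{<0}$ be generated by those with $j \ge 0$ and $j < 0$. The spaces $\RHom(B(-j),N)$ are finite-dimensional and vanish for $j \ll 0$. By~\eqref{eq:local-duality}, the spaces $\RHom(N,B(-j))$ are finite-dimensional and vanish for $j \gg 0$. So finitely many mutations move any $N$ into $\cW = \Pi_{<0}^\perp \cap {}^\perp\Pi_{\ge 0}$, and
\begin{equation*}
\Db(\gr B) = \langle \Pi_{\ge 0}, \cW, \Pi_{<0} \rangle, \qquad \cW \simeq \Db(\gr B)/\mathrm{Perf}.
\end{equation*}

By Serre's theorem and Morita equivalence, the quotient of $\Db(\gr B)$ by the finite-dimensional modules is $\Db(Y)$. We normalize the quotient functor $N \mapsto \widetilde N$ by $\widetilde B = E|_Y(-1)$. Then there is a triangle
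\begin{equation*}
\RG N \to N \to \bigoplus\nolimits_j \RHom(E|_Y, \widetilde N(j+1)),
\end{equation*}
and $F \mapsto \bigoplus_{j \ge 0} \RHom(E|_Y,F(j+1))$ is a fully faithful functor $\Db(Y) \to \Db(\gr B)$. By~\eqref{eq:local-duality}, $N$ lies in $\cW$ if and only if $N$ vanishes in degrees $< 0$ and $\RG N$ vanishes in degrees $\ge -i$. Equivalently, $N$ is the image under this functor of an object $F$ with $\RHom(E|_Y(j),F) = 0$ for $0 \le j < i$.

For $B = \Lambda$ we conclude from~\eqref{eq:fonarev} that $\cW = 0$. So the simple modules are perfect and $\Lambda$ has finite graded global dimension. For $B = \Lambda/f$ we get $\cW \simeq \cA_X$, and~\eqref{eq:sg} gives the equivalence. If $N \in \cW$, the projection of $N(1)$ to $\cW$ is the cone of $N_0 \otimes^{\mathrm L}_{B_0} B(1) \to N(1)$, whose image in $\Db(X)$ is~\eqref{eq:rotation}.

Finally, $X$ is smooth, so the sheaves $\cO_X(j)$ thickly generate $\Db(X)$. Hence the perfect complexes and the finite-dimensional modules together thickly generate $\Db(\gr \Lambda/f)$. This proves the last claim.
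\end{proof}

\subsection{Staircase complexes}
\label{ss:staircase}

Write $M = \Gr(k,V)$ and let $U = \bC^k$. Let $A = \Sym(U \otimes V^\vee)$ be the coordinate ring of $\Hom(U,V)$. A \emphsf{weight} is a nonincreasing sequence $\mu \in \bZ^k$. We compare weights entrywise, and for $j \in \bZ$ we write $\mu + j$ for the result of adding $j$ to every entry. The \emphsf{shape} of $\mu$ is the Young diagram $\mu - \mu_k$.

Let $P(\mu) = \Sigma^\mu U \otimes A$, a $\GL(U)$-equivariant $A$-module. On the open set of injective maps it descends to the bundle $\Sigma^\mu\cU$ on $M$, and the complement of this open set has codimension at least $2$. Therefore
\begin{equation*}
N \mapsto \overline N, \qquad \overline N_j \, \eps_a = \Hom_{\GL(U)}(\Sigma^{\kappa^a + j}U, N),
\end{equation*}
is an exact functor from equivariant $A$-modules to graded $\Lambda$-modules, and $\overline{P(\kappa^a + j)} = \eps_a\Lambda(-j)$.

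For a weight $\mu$ and $q \ge 0$, define a weight $\mu^{(q)}$ by
\begin{equation}
\label{eq:staircase}
\mu^{(q)}_i = \max\big( \mu_i, \min(\mu_k + q, \mu_{i-1} + 1) \big), \qquad \text{where } \mu_0 = \infty.
\end{equation}
The next lemma describes the staircase complexes of~\cite[Appendix~A]{DS} and~\cite{Fon}. We need it without any restriction on the size of $\mu$.

\begin{lemma}
\label{lem:staircase}
For every weight $\mu$ there is an equivariant quotient $N(\mu)$ of $P(\mu)$ such that:
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item \label{it:support}
If $\Sigma^\lambda U$ occurs in $N(\mu)$, then $\lambda \ge \mu$ and $\lambda_k = \mu_k$. Moreover, $\Sigma^\mu U$ occurs exactly once.
\item \label{it:resolution}
The map $P(\mu) \to N(\mu)$ extends to a finite equivariant resolution whose $q$-th term is a finite direct sum of copies of $P(\mu^{(q)})$.
\end{enumerate}
\end{lemma}

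\begin{proof}
Let $\ell$ and $Q$ be the tautological line subbundle and quotient bundle on $\bP(U)$. Let $\mu' = (\mu_1,\dots,\mu_{k-1})$, and let $N(\mu)$ be the module of global sections of
\begin{equation*}
\Sigma^{\mu'}Q \otimes \ell^{\mu_k} \otimes \Sym(Q \otimes V^\vee).
\end{equation*}
This sheaf is a sum of bundles $\Sigma^\alpha Q \otimes \ell^{\mu_k}$ with $\alpha \ge \mu'$, and $\alpha = \mu'$ occurs once. Such a bundle has global sections $\Sigma^{(\alpha,\mu_k)}U$ and no higher cohomology, which gives~\ref{it:support}.

Now resolve $\Sym(Q \otimes V^\vee)$ by the Koszul complex with terms $\ell^s \otimes \wedge^sV^\vee \otimes A$. By~\cite[Theorems~5.1.2 and~5.4.1]{Wey}, $N(\mu)$ has an equivariant resolution with $q$-th term
\begin{equation*}
\bigoplus\nolimits_p \rH^p\big(\Sigma^{\mu'}Q \otimes \ell^{\mu_k+q+p}\big) \otimes \wedge^{q+p}V^\vee \otimes A.
\end{equation*}
By the Borel--Weil--Bott theorem, the cohomology group here vanishes unless the sequence
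\begin{equation*}
(\mu_1, \dots, \mu_{k-p-1}, \ \mu_k + q, \ \mu_{k-p}+1, \dots, \mu_{k-1}+1)
\end{equation*}
is nonincreasing, and then it is the representation with this highest weight. In that case the sequence equals $\mu^{(q)}$. This proves~\ref{it:resolution}.
\end{proof}

For the rest of this subsection fix $a > 1$, and let $\bY' = \{\kappa^1,\dots,\kappa^{a-1}\}$. This set is closed under passing to subdiagrams. Define the \emphsf{height} of a weight by
\begin{equation*}
h(\mu) = \min \{\, j \in \bZ \mid (\mu - j)_+ \in \bY' \,\},
\end{equation*}
where $(-)_+$ replaces negative entries by $0$. The function $h$ is monotone and satisfies $h(\mu+1) = h(\mu)+1$. Diagrams in $\bY'$ have fewer than $k$ rows, so $h(\mu) \ge \mu_k$, with equality exactly when the shape of $\mu$ is in $\bY'$. Also $h(\kappa^a) = 1$.

Suppose the shape of $\mu$ is not in $\bY'$. By~\eqref{eq:staircase} we have $\mu_i^{(1)} = \max(\mu_i,\mu_k+1)$ and $\mu^{(q+1)} \le \mu^{(q)} + 1$. Hence
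\begin{equation}
\label{eq:height}
h(\mu^{(1)}) = h(\mu), \qquad \mu^{(1)}_k = \mu_k + 1, \qquad h(\mu^{(q)}) \le h(\mu) + q - 1 \quad \text{for } q \ge 1.
\end{equation}
These relations give an induction principle.

\begin{lemma}
\label{lem:induction}
Let $\Theta$ be an exact functor from equivariant $A$-modules to complexes of vector spaces in homological degrees $\ge 0$, and let $j_0 \in \bZ$. Assume that whenever $h(\mu) + q < j_0$ we have:
\begin{enumerate}[label={\textup{(\roman*)}}]
\item $\rH_q\Theta(P(\mu)) = 0$ if the shape of $\mu$ is in $\bY'$; and
\item $\rH_q\Theta(N(\mu)) = 0$ if the shape of $\mu$ is not in $\bY'$.
\end{enumerate}
Then $\rH_q\Theta(P(\mu)) = 0$ for all $\mu$ and $q$ with $h(\mu) + q < j_0$.
\end{lemma}

\begin{proof}
We use induction on $q$, and for fixed $q$ on $h(\mu) - \mu_k$. There is nothing to prove for $q < 0$, and the case $h(\mu) = \mu_k$ is~(i). Otherwise, by~(ii) it suffices to show that $\rH_q\Theta$ vanishes on the kernel of $P(\mu) \to N(\mu)$. By Lemma~\ref{lem:staircase}\ref{it:resolution}, this holds if $\rH_{q-s+1}\Theta(P(\mu^{(s)})) = 0$ for all $s \ge 1$. By~\eqref{eq:height} we have $h(\mu^{(s)}) + q - s + 1 < j_0$. So the induction hypothesis applies: for $s \ge 2$ the homological degree has dropped, and for $s = 1$ the difference $h(\mu) - \mu_k$ has dropped.
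\end{proof}

\subsection{Linearity estimates}
\label{ss:estimates}

Put $\eps_{<a} = \eps_1 + \dots + \eps_{a-1}$ and $\Lambda_{<a} = \eps_{<a}\Lambda\eps_{<a}$. By Lemma~\ref{lem:staircase}\ref{it:support},
\begin{equation}
\label{eq:killed}
\overline{N(\mu)} \, \eps_{<a} = 0 \quad \text{if the shape of $\mu$ is not in $\bY'$.}
\end{equation}

\begin{lemma}
\label{lem:regularity}
For every finitely generated graded left or right $\Lambda_{<a}$-module there is a constant $c$ such that the $q$-th term of its minimal projective resolution is generated in degrees $\le q + c$.
\end{lemma}

\begin{proof}
Let $L$ be a simple left module in degree $0$. Call a right module $Y$ \emphsf{linearly bounded} if there is a constant $c$ with $\Tor_q(Y,L)_j = 0$ for $j > q + c$. Among the terms of a short exact sequence, if two are linearly bounded then so is the third.

Apply Lemma~\ref{lem:induction} with $j_0 = j$ to the degree $j$ part of $\overline N \eps_{<a} \otimes^{\mathrm L}_{\Lambda_{<a}} L$, computed with a projective resolution of $L$. Condition~(i) holds because in that case $\overline{P(\mu)}\eps_{<a}$ is projective and generated in degree $\mu_k = h(\mu)$. Condition~(ii) holds by~\eqref{eq:killed}. So all modules $\overline{P(\mu)}\eps_{<a}$ are linearly bounded, and hence so are all $\overline{N(\mu)}\eps_{<a}$. For $b < a$, the module $\overline{N(\kappa^b)}\eps_{<a}$ is finite-dimensional. Its composition factors are $L_b$, which occurs once, and modules $L_{b'}$ with $b < b' < a$. By descending induction on $b$, all simple right modules are linearly bounded.

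Thus $\Tor_q(L',L)$ lies in degrees $\le q + \mathrm{const}$ for every simple right module $L'$ and simple left module $L$. This statement is left-right symmetric, so it suffices to treat a finitely generated right module $Y$. Tensoring $Y$ with the Koszul complex on a basis of $R_1$ gives a complex with finite-dimensional homology, whose $\Tor$ with $L$ therefore satisfies a bound of the same form. This $\Tor$ contains $\Tor(Y,L)$ as a direct summand, because $R_1$ kills $L$.
\end{proof}

For $a > 1$, let $Q \to \eps_a\Lambda\eps_{<a}$ and $Q' \to \eps_{<a}\Lambda\eps_a$ be the minimal projective resolutions of these right and left $\Lambda_{<a}$-modules. Define complexes of projective right and left $\Lambda$-modules by
\begin{equation*}
\Delta_a = \cone(Q \otimes_{\Lambda_{<a}} \eps_{<a}\Lambda \to \eps_a\Lambda), \qquad
\nabla_a = \cone(\Lambda\eps_{<a} \otimes_{\Lambda_{<a}} Q' \to \Lambda\eps_a),
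\end{equation*}
and put $\Delta_1 = \eps_1\Lambda$ and $\nabla_1 = \Lambda\eps_1$. By construction and Lemma~\ref{lem:regularity}, they have the following properties:
\begin{enumerate}[label={\textup{(P\arabic*)}}]
\item \label{P1}
The terms in degree $0$ are $\eps_a\Lambda$ and $\Lambda\eps_a$. The terms in degree $q \ge 1$ are finite sums of modules $\eps_b\Lambda(-j)$, respectively $\Lambda\eps_b(-j)$, with $b < a$ and $0 \le j \le q + \mathrm{const}$.
\item \label{P2}
The complexes $\Delta_a\eps_b$ and $\eps_b\nabla_a$ are acyclic for $b < a$.
\end{enumerate}
The constant in~\ref{P1} will do no harm. In the next estimate, however, it is essential that there is no such constant.

\begin{proposition}
\label{prop:layers}
The complex of $R$-modules $\Delta_a \otimes_\Lambda \nabla_b$ is acyclic if $a \ne b$, and equals $R$ if $a = b = 1$. For $a > 1$ we have
\begin{equation*}
\rH_q(\Delta_a \otimes_\Lambda \nabla_a)_j = 0 \qquad \text{for all } j > q.
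\end{equation*}
\end{proposition}

\begin{proof}
The first sentence follows from~\ref{P1} and~\ref{P2}, which also show that $\Delta_a \otimes_\Lambda \nabla_a$ is quasi-isomorphic to $\eps_a\nabla_a = \overline{P(\kappa^a)} \otimes_\Lambda \nabla_a$. Apply Lemma~\ref{lem:induction} with $j_0 = j+1$ to
\begin{equation*}
\Theta(N) = (\overline N \otimes_\Lambda \nabla_a)_j.
\end{equation*}
Condition~(i) holds by~\ref{P2}. If the shape of $\mu$ is not in $\bY'$, then by~\eqref{eq:killed} and~\ref{P1} the complex $\Theta(N(\mu))$ is the space $\overline{N(\mu)}_j\,\eps_a$ in homological degree $0$. By Lemma~\ref{lem:staircase}\ref{it:support} it vanishes unless $\mu_k = j$, and in that case $h(\mu) \ge j + 1$. So~(ii) holds as well. Since $h(\kappa^a) = 1$, we conclude that $\rH_q\Theta(P(\kappa^a)) = 0$ for $q < j$.
\end{proof}

\section{Applications}
\label{sec:applications}

We now assume $3 \le d \le n$ and construct a triangular system on $\cC = \MF(\Lambda,f) \simeq \cA_X$. In~\S\ref{ss:good} we truncate the complexes $\Delta_a$ and $\nabla_a$. In~\S\ref{ss:functors} we turn bounded complexes into functors and estimate their effect on phases. The proofs are completed in~\S\ref{ss:final}.

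Cubic hypersurfaces need some auxiliary variables, whose role is to cancel the Pl\"ucker quadrics by Kn\"orrer periodicity (cf.~\cite{Isik, Hir}). For $d \ge 4$ these variables are absent, and the arguments of~\S\ref{ss:functors} simplify considerably.

\begin{setup}
\label{setup:fermat}
Let $S_0 = \Sym(R_1)$ and let $W_0 \in S_0$ be a lift of $f$. If $d \ge 4$, put $m = 0$. If $d = 3$, let $g_1,\dots,g_m \in S_0$ be a basis of the Pl\"ucker quadrics. Let
\begin{equation*}
K = S_0 \otimes \wedge(\xi_1,\dots,\xi_m), \qquad \partial\xi_i = g_i,
\end{equation*}
be the Koszul DG algebra. It maps onto $R$, with $\xi_i \mapsto 0$.

Let $y = (y_1,\dots,y_m)$ be variables of degree $1$. Write the degree $d$ form $W_0 + \sum y_ig_i$ as a sum of $\nu$ $d$-th powers of linear forms in $S_0[y]$. After adding pairs of terms which cancel, we may assume that these forms span $S_0[y]_1$ and that $\nu > d$. With $S$ and $W$ as in Theorem~\ref{thm:ALT}, we obtain surjections
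\begin{equation*}
S \to S_0[y] \to R[y], \qquad W \mapsto W_0 + \sum\nolimits_i y_ig_i \mapsto f.
\end{equation*}
Let $\cM = \MF(S,W)$, and let $\sigma = (Z,\cP)$ be the stability condition of Theorem~\ref{thm:ALT}. Thus the functor $(-j)[q]$ adds $q - 2j/d$ to all phases.
\end{setup}

\subsection{Good complexes}
\label{ss:good}

\begin{definition}
A complex $C$ of graded $R$-modules is \emphsf{good} if $\Tor^K_q(C,\bC)_j = 0$ whenever $2j > dq$.
\end{definition}

\begin{lemma}
\label{lem:tor}
In Setup~\textup{\ref{setup:fermat}}, the following hold:
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item \label{it:tor-k}
$\Tor^K_q(\bC,\bC)_j = 0$ unless $j = q$.
\item \label{it:tor-fg}
If $C$ is a bounded complex of finitely generated graded $R$-modules, there is a constant $c$ with $\Tor_q^K(C,\bC)_j = 0$ for $j > q + c$.
\item \label{it:tor-R}
$R$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
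\ref{it:tor-k} Tate's resolution of $\bC$ is obtained from $K$ by adjoining exterior variables with $(q,j) = (1,1)$ and divided power variables with $(q,j) = (2,2)$.

\ref{it:tor-fg} As at the end of the proof of Lemma~\ref{lem:regularity}, tensoring with the Koszul complex on $R_1$ reduces this to~\ref{it:tor-k}.

\ref{it:tor-R} The Pl\"ucker ring is Koszul~\cite{Kem}. Hence in its minimal model $S_0[\Xi_1,\Xi_2,\dots]$, the variables $\Xi_q$ of homological degree $q$ have internal degree $q+1$; see~\cite[\S7.2]{Avr} and~\cite{ACI}. The model is free over $S_0$ on monomials with $j \le 2q$, which settles the case $d \ge 4$. If $d = 3$ then $K = S_0[\Xi_1]$, and the model is semifree over $K$ on the monomials in $\Xi_2, \Xi_3, \dots$, which satisfy $2j \le 3q$.
\end{proof}

Let $\Delta_a^l \subset \Delta_a$ and $\nabla_a^l \subset \nabla_a$ be the subcomplexes formed by the terms of homological degree~$\le l$.

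\begin{proposition}
\label{prop:good}
For $l \gg 0$, the complexes $\Delta^l_a \otimes_\Lambda \nabla^l_b$ are good for all $a$ and $b$.
\end{proposition}

\begin{proof}
The complex $\Delta_a \otimes_\Lambda \nabla_b$ is good by Proposition~\ref{prop:layers}. Indeed, it is acyclic, or equal to $R$, or its homology in each degree $q \ge 0$ is an iterated extension of modules $\bC(-j)$ with $j \le q$; so parts~\ref{it:tor-R} and~\ref{it:tor-k} of Lemma~\ref{lem:tor} apply.

Let $Y$ be its quotient by $\Delta^l_a \otimes_\Lambda \nabla^l_b$. The term $Y_q$ vanishes for $q \le l$. By~\ref{P1} it is a sum of modules $\eps_{a'}\Lambda\eps_{b'}(-j)$ with $j \le q + \mathrm{const}$. Applying Lemma~\ref{lem:tor}\ref{it:tor-fg} to the finitely many modules $\eps_{a'}\Lambda\eps_{b'}$, we find a constant $c$, independent of $l$, such that $\Tor^K_q(Y[-1],\bC)_j = 0$ unless $q \ge l$ and $j \le q + c$. For $l \ge 2c$ these inequalities give $2j \le 3q \le dq$. So $Y[-1]$ is good, and the claim follows from the triangle $Y[-1] \to \Delta^l_a \otimes_\Lambda \nabla^l_b \to \Delta_a \otimes_\Lambda \nabla_b$.
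\end{proof}

\subsection{Functors to the Fermat category}
\label{ss:functors}

Let $\Delta$ and $\nabla$ be bounded complexes of finitely generated graded projective right and left $\Lambda$-modules. We define functors $\cC \to \cM$ by
\begin{equation*}
c_\Delta(F) = \underline{\Hom}_\Lambda(\Delta,F) \otimes \bC[y], \qquad s_\nabla(F) = (F \otimes_\Lambda \nabla) \otimes \bC[y],
\end{equation*}
where $\underline{\Hom}$ is the graded inner Hom and $S$ acts through $R[y]$.

\begin{lemma}
\label{lem:adjoint}
If $N \in \cM$ is a free factorization of finite rank, then
\begin{equation*}
c_\Delta^*(N) \cong \big( N \otimes_S (\Delta \otimes \bC[y]) \big)(-m)[m] \quad \text{in } \Fact(\Lambda,f).
\end{equation*}
\end{lemma}

\begin{proof}
Put $Y = N \otimes_S (\Delta \otimes \bC[y])$. Its terms are finitely generated projective $\Lambda[y]$-modules, and by~\eqref{eq:nilpotent} each $y_i^\beta$ acts on it null-homotopically. So $Y$ is a direct summand of $Y/(y_1^\beta,\dots,y_m^\beta)$. As $\cC$ is idempotent complete, $Y$ lies in $\cC$ when regarded as a factorization over $\Lambda$. For $F \in \cC$ we have
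\begin{equation*}
\Hom(N,c_\Delta F) = \Hom_{\Lambda[y]}(Y, F \otimes \bC[y]).
\end{equation*}
Because the $y_i$ act nilpotently on $Y$, the functor $\Hom_{\Lambda[y]}(Y,-)$ inverts every morphism which becomes invertible after tensoring with the Koszul complex on $y$. The local cohomology complex of $\bC[y]$ at the origin is $\bC[y]^*(m)[-m]$, and both natural morphisms
\begin{equation*}
F \otimes \bC[y] \longleftarrow F \otimes \bC[y]^*(m)[-m] \longrightarrow \underline{\Hom}_{\bC}(\bC[y],F)(m)[-m]
\end{equation*}
have this property. Therefore $\Hom(N,c_\Delta F) \cong \Hom_\Lambda(Y,F(m)[-m])$, naturally in $F$.
\end{proof}

\begin{proposition}
\label{prop:phases}
If $\Delta \otimes_\Lambda \nabla$ is good, then $s_\nabla \circ c_\Delta^*$ preserves $\cP(>\phi)$ for every $\phi$.
\end{proposition}

\begin{proof}
Fix a free factorization $N \in \cP(>\phi)$ of finite rank. Let $y'$ be a second copy of the variables $y$, and put $u_i = y'_i - y_i$. For a graded DG $K$-module $C$ which is finitely generated over $S_0$, consider
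\begin{equation*}
\cK_C = \Big( C \otimes \bC[y,y'], \ \partial_C + \sum\nolimits_i u_i\xi_i \Big).
\end{equation*}
We let $S$ act on the left through $S_0[y]$ and on the right through $S_0[y']$. The square of the displayed operator is $\sum u_ig_i$, the difference of the two actions of $W$. So
\begin{equation*}
T(C) = (N \otimes_S \cK_C)(-m)[m]
\end{equation*}
is an object of $\Fact(S,W)$. This construction commutes with twists, shifts, and cones. By Lemma~\ref{lem:adjoint} we have $s_\nabla c_\Delta^*(N) \cong T(\Delta \otimes_\Lambda \nabla)$. We must show that this object lies in $\cP(>\phi)$.

\emph{Step 1: $T(K) \in \cP(>\phi)$.}
The object $\cK_K$ is the Koszul factorization of $\sum u_ig_i$. Since $u_1,\dots,u_m$ is a regular sequence, its projection onto $(S_0[y,y']/(u)) \cdot \xi_1 \cdots \xi_m$ is an isomorphism in the derived category of factorizations. Thus $T(K) \cong (N \otimes_S S_0[y])(-3m)[2m]$. The functor $(-3m)[2m]$ is the identity, because $m = 0$ or $d = 3$. The kernel of $S \to S_0[y]$ is generated by linear forms, so $N \otimes_S S_0[y]$ is an iterated extension of objects $N(-q)[q]$ with $q \ge 0$. These lie in $\cP(>\phi)$.

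\emph{Step 2: there is a constant $\gamma$ such that $T(C) \in \cP(>\phi)$ whenever $\Tor^{S_0}_q(C,\bC)_j = 0$ for $q - 2j/d < \gamma$.}
By~\eqref{eq:nilpotent}, both $y_i^\beta$ and $(y_i')^\beta$ act by zero on $T(C)$, and hence so does $u_i^{2\beta}$. The same holds for the quotients of $T(C)$ by powers of the other $u_{i'}$. Therefore $T(C)$ is a direct summand of $T(C)/(u_1^{2\beta},\dots,u_m^{2\beta})$. The $u$-adic filtration exhibits this quotient as an iterated extension of the objects
\begin{equation*}
\big( N \otimes_S (C \otimes \bC[y]) \big)(-m-p)[m], \qquad 0 \le p \le 2\beta m.
\end{equation*}
Here $C$ enters only as a bounded complex of $S_0$-modules, so we may replace it by its minimal free resolution. By Step~1 these objects are then iterated extensions of $T(K)(-j-m-p)[q+m]$, where $\Tor^{S_0}_q(C,\bC)_j \ne 0$. So $\gamma = 2\beta m$ works.

\emph{Step 3.}
Let $C = \Delta \otimes_\Lambda \nabla$. Take its minimal semifree resolution over $K$, which has a basis indexed by a basis of $\Tor^K(C,\bC)$. Let $C'$ be the DG submodule generated by the basis elements of homological degree $\le q_0$, and let $C'' = \cone(C' \to C)$. Since $C$ is good, $C'$ is a finite iterated cone of modules $K(-j)[q]$ with $q - 2j/d \ge 0$. So $T(C') \in \cP(>\phi)$ by Step~1.

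By Lemma~\ref{lem:tor}\ref{it:tor-fg}, $C''$ is quasi-isomorphic to a semifree $K$-module whose basis elements have $q > q_0$ and $j \le q + c$, with $c$ independent of $q_0$. Hence $\Tor_q^{S_0}(C'',\bC)_j = 0$ unless $q > q_0$ and $j \le q + c + m$. As $d \ge 3$, for $q_0 \gg 0$ these inequalities force $q - 2j/d \ge \gamma$. Then $T(C'') \in \cP(>\phi)$ by Step~2, and so $T(C) \in \cP(>\phi)$.
\end{proof}

\subsection{Proofs of the main results}
\label{ss:final}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
By Proposition~\ref{prop:orlov}, we may replace $(\cA_X,\rO)$ by $(\cC,(1))$. Choose $l$ as in Proposition~\ref{prop:good}, and put
\begin{equation*}
c_a = c_{\Delta_a^l}, \qquad e_a = c_{\eps_a\Lambda} = s_{\Lambda\eps_a}, \qquad s_a = s_{\nabla_a^l}.
\end{equation*}
The inclusions $\eps_a\Lambda \to \Delta^l_a$ and $\Lambda\eps_a \to \nabla^l_a$ give morphisms $c_a \to e_a \to s_a$. By~\ref{P1}, their cones are iterated extensions of shifts and twists of the functors $e_b$ with $b < a$. This is condition~\ref{it:triangularity} of Definition~\ref{def:system}.

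For condition~\ref{it:generation}, let $\cC' \subset \cC$ be the thick subcategory generated by the images of the $e_a^*$. It is stable under twists. By Lemma~\ref{lem:adjoint}, it contains $N \otimes_S (\Delta \otimes \bC[y])$ for every free factorization $N \in \cM$ of finite rank and every $\Delta$ as in~\S\ref{ss:functors}. Take for $\Delta$ a finite projective resolution of $L_a$. Take for $N$ the tensor product of a nonzero minimal factorization $N'$ with the Koszul complex on lifts of $y_1,\dots,y_m$ to $S$. We find that $N' \otimes_S L_a \in \cC'$. This factorization has zero differentials, so it is a nonzero direct sum of shifts and twists of $L_a$. Hence $\cC' = \cC$ by Proposition~\ref{prop:orlov}.

So we have a triangular system, and all of its functors commute with the twist. The stability condition $\sigma$ has a mass--Hom bound by Lemma~\ref{lem:fermat-mass}. The functors $s_b \circ c_a^*$ preserve $\cP(>\phi)$ by Propositions~\ref{prop:good} and~\ref{prop:phases}. Now Theorem~\ref{thm:inducing}\ref{it:inducing-stab} gives the required stability condition.
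\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:applications}}]
\ref{it:noetherian} By Bridgeland's deformation theorem~\cite{Bri}, we may perturb the central charge so that it takes values in $\mathbf{Q} \oplus i\mathbf{Q}$. The heart is then noetherian by~\cite[Proposition~5.0.1]{AP}.

\ref{it:residual} In~\eqref{eq:kuznetsov}, mutate all exceptional objects other than the line bundles $\cO_X(j)$ to the left of these line bundles. This shows that $\cR_X$ is equivalent to a category of the form $\langle \cA_X, F_1, \dots, F_p \rangle$ with $F_i$ exceptional. We add the $F_i$ one at a time. On the preceding part, the functor $\RHom(-,F_i)$ is represented by a bounded object. So after shifting $F_i$ there are no morphisms of degree $\le 0$ from the heart of that part to $F_i$, and the t-structures glue by~\cite[Lemma~2.1]{CP}.

\ref{it:moduli} By~\cite[Theorem~2.35 and Proposition~2.41]{HLR}, this holds for every stability condition with a mass--Hom bound on a smooth and proper category over $\bC$.
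\end{proof}

\end{document}
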